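# Compact Bonnet pairs of every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ we construct two non-congruent smooth immersions of the closed oriented surface of genus $g$ into $\mathbb R^3$ with the same metric and the same mean curvature function. The only compact examples known before were tori.

## 1. Introduction

A *Bonnet pair* is a pair of non-congruent immersions of a surface into $\mathbb R^3$ with the same metric and mean curvature. Lawson and Tribuzy [LT] proved that there is no compact pair of genus zero, and asked whether compact pairs exist. Non-existence is known under various extra hypotheses [S, JMN].

Bobenko, Hoffmann and Sageman-Furnas [BHS] found the first compact pairs, which are real analytic tori. The case of genus $g\ge2$ has remained open; see [SV, Remark 18] for a statement from October 2026. It does not follow from the torus case, since a higher genus cover of a torus is branched.

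**Theorem.** *Let $\Sigma$ be a closed oriented surface of genus $g\ge2$. There are $C^\infty$ immersions $F^\pm:\Sigma\to\mathbb R^3$ such that:*

1. *$F^+$ and $F^-$ induce the same metric and the same mean curvature function;*
2. *$F^-\ne\Phi\circ F^+\circ\varphi$ for every isometry $\Phi$ of $\mathbb R^3$ and every diffeomorphism $\varphi$ of $\Sigma$;*
3. *the metric has no nontrivial isometry and is not a pullback under a covering of degree greater than one.*

*In each genus there are uncountably many such pairs with mutually non-homothetic metrics.*

With [LT] and [BHS], this shows that **a closed oriented surface carries a Bonnet pair if and only if its genus is positive.** We do not obtain real analytic or constant mean curvature examples. Section 7 notes that the two immersions cannot both be embeddings.

**Method.** We use the gauge-theoretic description of applicable surfaces in Pember [P], which for isothermic surfaces goes back to work such as [BDPP]. A surface is encoded by a quadratic differential and a closed form $\eta=Y\wedge\star dY$, and $d+t\eta$ is a pencil of flat connections. We prescribe the holonomy of this pencil. If it is trivial modulo $t^2$, then $\eta$ is exact, and Bianchi's construction, in the form given in [KPP, BHPS], yields a closed Bonnet pair.

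Flatness couples a $\bar\partial$-equation to a hyperbolic equation. Reflection symmetry makes the hyperbolic equation globally solvable with free data on an arc. This freedom lets us use Mergelyan approximation to reduce the period problem to a control problem for Hill's equation. Combining approximation with a family that dominates the periods is an idea from minimal surface theory [AF].

## 2. From flat connections to Bonnet pairs

Let $\Sigma$ be a closed Riemann surface with a holomorphic quadratic differential $Q$ whose zeros are simple. Let $\Sigma^*$ be the complement of the zeros. There we use flat coordinates $z=u+iv$ with $Q=dz^2$, unique up to $z\mapsto\pm z+\text{const}$. At a zero there is a holomorphic coordinate $w$ with $z=w^{3/2}$.

A pair of smooth functions $c=r+ip:\Sigma^*\to\mathbb C$ and $B:\Sigma^*\to\mathbb R$ is *admissible* if
$$2c_{\bar z}=BB_u,\qquad B_{uv}=pB,\tag{1}$$
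and if, near each zero, $B=0$ and $c+\frac7{18}w^{-3}$ extends holomorphically. System (1) is a form of Calapso's equation; compare [BPP].

Put $\mathbb D=\mathbb R[t]/(t^2)$ and $V=\mathbb R^{4,1}\otimes\mathbb D$. The words spacelike and timelike refer to reduction modulo $t$. Consider frames $(Y,Y_u,Y_v,N,Z)$ of $V$ in which $Y_u,Y_v,N$ are orthonormal, while $Y,Z$ are null, orthogonal to those three, and satisfy $\langle Y,Z\rangle=-1$. The system
$$\begin{aligned}
&Y_{uu}=Z-(r+t)Y,\qquad Y_{uv}=pY,\qquad Y_{vv}=Z+(r+t)Y+BN,\\
&N_u=-B_uY,\qquad N_v=-BY_v,\\
&Z_u=-(r+t)Y_u+pY_v-B_uN,\qquad Z_v=pY_u+(r+t)Y_v
\end{aligned}\tag{2}$$
preserves these inner products. Cross-differentiation shows that its integrability condition is (1). Both systems are invariant under $z\mapsto-z$, and under $z\mapsto\pm\bar z$ combined with $c\mapsto\bar c$.

Where $B=0$, the vector $N$ is constant. We can then identify $N^\perp$ with the Hermitian $2\times2$ matrices, with quadratic form $-\det$, so that
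$$Y=\psi\psi^*,\quad Y_u=\psi_z\psi^*+\psi\psi_z^*,\quad Y_v=i(\psi_z\psi^*-\psi\psi_z^*),\quad Z=2\psi_z\psi_z^*.$$
Here the column vector $\psi$ solves Hill's equation
$$\psi_{zz}+\tfrac12(c+t)\psi=0,\qquad\det(\psi,\psi_z)=1.\tag{3}$$

At a zero of $Q$, equation (3) becomes
$$w^2\psi_{ww}-\tfrac12w\psi_w+\big(-\tfrac7{16}+O(w^3)\big)\psi=0.$$
The exponents $-\frac14,\frac74$ differ by two and the perturbation has order three, so there is no logarithm. Thus $w^{1/4}\psi$ is holomorphic, is nonzero at $0$, and has no linear term. It follows that (2) has no holonomy around the zero, and that
$$Y=|w|^{-1/2}\tilde Y,\quad\text{with $\tilde Y$ and $w^{-1}\tilde Y_w$ smooth and }\tilde Y(0)\ne0.\tag{4}$$

**Proposition 1.** *Suppose (2) has trivial holonomy over $\mathbb D$. For each unit timelike $e\in\mathbb R^{4,1}$ there is a Bonnet pair $F^\pm:\Sigma\to\mathbb R^3$ with metric*
$$h_e=\langle Y|_{t=0},e\rangle^2|Q|.$$

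*Proof.* Write the frame as $1+t\Xi$ applied to its value at $t=0$. In this proof $Y$ denotes the value at $t=0$. With $(a\wedge b)y=\langle a,y\rangle b-\langle b,y\rangle a$, system (2) gives
$$d\Xi=\eta:=Y\wedge(Y_u\,du-Y_v\,dv).$$
By (4), $\eta=2\operatorname{Re}(\tilde Y\wedge w^{-1}\tilde Y_w\,d\bar w)$ is smooth at the zeros. Hence $\eta$ is exact on $\Sigma$.

Identify $e^\perp$ with the quaternions. After changing the sign of $e$ if necessary, write $Y=\lambda(x+e)$ with $|x|=1$ and $\lambda>0$. Then $\eta=(x+e)\wedge\omega$, where $\omega=\lambda^2(x_u\,du-x_v\,dv)$. The imaginary forms $\bar x\omega$ and $\omega\bar x$ are constant linear images of $x\wedge\omega$. So there are smooth maps $F^\pm:\Sigma\to\operatorname{Im}\mathbb H$ with
$$dF^+=\bar x\omega,\qquad dF^-=\omega\bar x=x\,dF^+\bar x.$$
Both induce $\lambda^2|dz|^2$. By (4) this metric is also positive definite at the zeros, so both maps are immersions.

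Write $\bar x\,dx=\lambda^{-1}(e_1du+e_2dv)$ with $e_1,e_2$ orthonormal. Then $dF^+=\lambda(e_1du-e_2dv)$. The normals $n^+=e_1e_2$ and $n^-=xn^+\bar x$ induce the same orientation, and
$$\bar x\,dn^-x=dn^++2\lambda^{-1}(e_1dv-e_2du).$$
Therefore $II^+-II^-=4\,du\,dv$, which is nonzero and trace-free. The mean curvatures agree. A congruence would force $II^-=-II^+$, hence $H\equiv0$, which is impossible on a closed surface. ∎

## 3. The surface and its closing conditions

Put $\ell=g-1$. Let $G\subset O(4)$ be generated by reflections $s_L,s_T,s_0,s_R$ in four unit vectors that are mutually orthogonal, except that the last two make the angle $\pi/\ell$. Then $|G|=8\ell$. When $\ell=1$, we have $s_0=s_R$. Put $\iota=s_Ls_0$.

Let $R_\varepsilon=[0,\pi]\times[-3,\varepsilon]$. For $\varepsilon>0$, form $\Sigma_\varepsilon$ from the tiles $\{s\}\times R_\varepsilon$, $s\in G$, by the following gluings.

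| Side | Gluing |
|---|---|
| left | $(s,z)\sim(ss_L,z)$ |
| top | $(s,z)\sim(ss_T,z)$ |
| right | $(s,z)\sim(ss_R,z)$ |
| bottom, $1\le u\le\pi$ | $(s,z)\sim(ss_L,z)$ |
| bottom, $0\le u\le1$ | $(s,u-3i)\sim(s\iota,1-u-3i)$ |

We call the first four *mirror sides* and the last the *folded side*.

Use the coordinate $z$ on tiles with $\det s=1$ and $\bar z$ on the others. This defines a connected closed Riemann surface with a quadratic differential $Q$ and an action of $G$. The only cone points come from $-3i$ and $1-3i$. Each has angle $\frac\pi2+\pi+\pi+\frac\pi2=3\pi$, and there are $4\ell$ of them. So $Q$ has $4\ell$ simple zeros, and $\Sigma_\varepsilon$ has genus $g$.

A function is *symmetric* if it is preserved by the orientation-preserving elements of $G$ and conjugated by the others. Above the bottom of the tiles, we regard symmetric functions as $2\pi$-periodic in $u$, with even real part and odd imaginary part.

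Let $o$ be the corner $-3i$ of the base tile $s=1$, and let $\Delta$ be the closed flat disc of radius $\frac14$ about $o$. Three segments start at $o$:

- $\gamma_1$, the left side of the base tile;
- $\gamma_2$, which runs to the midpoint $\frac12-3i$ of its folded side;
- $\gamma_3$, the bottom mirror side of the tile $\iota$.

The reflection $s_L$ fixes $\gamma_1\cup\gamma_3$ pointwise.

Let $(c,B)$ be a symmetric admissible pair with $B=0$ near $\Delta\cup\gamma_2$. Fix an initial frame at $\gamma_1\cap\partial\Delta$, once and for all. Put $S=N$ and $L=Y_u$ at that point, and let $W=\{S,L\}^\perp$. Solve (2) along $\partial\Delta$ and the three segments, and set
$$T=Y_v\text{ at the end of }\gamma_1,\qquad \Pi=(Y_u,Y_v)\text{ at the end of }\gamma_2,\qquad m=Y_u\text{ at the end of }\gamma_3.$$
The symmetry $s_L$ acts on the frame by reflection in $L$, so $T,m\perp L$. Let $T^\circ,m^\circ\in W$ be their projections to $S^\perp$. The pair $\Pi$ lies in the manifold $\mathrm{St}$ of orthonormal spacelike pairs in $S^\perp$, which has real dimension $10$.

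Orient $W$. Given a timelike $C\in W$ and a vector $y\in W$ independent of $C$ modulo $t$, apply Gram–Schmidt to $(C,y)$ and complete to a positive orthonormal basis $(f_0,f_1,f_2)$. Define
$$q(y,C)=\cos(\pi/\ell)f_1+\sin(\pi/\ell)f_2.$$

**Lemma 2.** *Let $C$ be a positive real multiple of $T^\circ$. Suppose $C$ is timelike, $m^\circ$ is spacelike, and*
$$\langle m^\circ,C\rangle=0,\qquad \Pi=(L,q(m^\circ,C)).\tag{5}$$
*Then (2) has trivial holonomy. Moreover, $Y|_{t=0}$ is equivariant under a faithful representation of $G$.*

*Proof.* Let $\Gamma$ be the group of lifts of elements of $G$ to the universal cover of $\Sigma_\varepsilon$. There is no holonomy around the zeros, so symmetry gives a representation $\rho:\Gamma\to O(V)$ with
$$(Y,N,Z)\circ s=\rho(s)(Y,N,Z).$$
The group $\Gamma$ acts simply transitively on tiles. It is therefore generated by the reflections in the four mirror sides of the base tile and the half-turn about the end of $\gamma_2$.

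Evaluating at fixed points identifies their images. A side reflection acts by reflection in the derivative of $Y$ normal to that side. The half-turn acts by the map $j$ that is $-1$ on the span of $\Pi=(L,q)$ and $+1$ on its orthogonal complement. Thus the left, top, right and bottom mirrors have reflection vectors $L$, $T$, $jm$ and $jL=-L$.

The map $j$ fixes $S$ and $C$, hence $T$. The top and right sides meet orthogonally, so
$$0=\langle jm,T\rangle=\langle m,T\rangle=\langle m,S\rangle\langle T,S\rangle.$$
Since $T^\circ$ is timelike, $\langle T,S\rangle^2=1-\langle T^\circ,T^\circ\rangle$ is a unit of $\mathbb D$. Hence $m=m^\circ=f_1$.

The vectors $L,T,q,-jm$ now lie in the real span of the orthonormal system $L,T,f_1,f_2$. They make the angles used to define $G$. On all five generators, $\rho$ therefore agrees with the projection $\Gamma\to G$ followed by this reflection representation of $G$, which is faithful modulo $t$. So $\rho$ is trivial on $\pi_1\Sigma_\varepsilon=\ker(\Gamma\to G)$. ∎

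## 4. Solving the flatness equations

Let $M$ be the union of the truncated tiles $\{s\}\times R_0$ for $s\in\langle s_L,s_0,s_R\rangle$. It is a compact bordered Riemann surface, independent of $\varepsilon$.

Its quotient by the orientation-preserving symmetries is a closed disc $D$. Explicitly, $D$ is the cylinder $(\mathbb R/2\pi\mathbb Z)\times[-3,0]$ with each of the bottom arcs $[-1,0]$, $[0,1]$, $[1,2\pi-1]$ folded at its midpoint. Extending the cylinder to $v<1$ gives an open disc $D'$.

A *seed* is a symmetric meromorphic function $a$ on $D'$ whose only pole is at $o$, with principal part $-\frac7{18}w^{-3}$. We also regard it as a function on $M$. Put
$$U=[0,2]\times[-1,0],\qquad U_0=[0,\tfrac32]\times[-3,-1].$$

**Proposition 3.** *There are constants $\kappa\in(0,1)$ and $K$, depending only on $g$, with the following property. Let $\beta\in C_c^\infty(-1,0)$ be real, let $a$ be a seed, and suppose*
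$$\|\beta\|_{C^2}\le\kappa,\qquad \nu:=\|\operatorname{Im}a\|_{C^2(U)}\le\kappa.$$
*For all small $\delta>0$, and then all small $\varepsilon>0$, there is a symmetric admissible pair on $\Sigma_\varepsilon$ such that:*

1. *$\sup_M|c-a|\le K\nu+O(\delta)$, $\|B\|_{C^1(M)}=O(\delta)$, and $B=0$ on $U_0$;*
2. *$B(0,v)=\delta\beta(v)$ for $v\le0$;*
3. *on $[0,\varepsilon]$ the function $B(0,v)$ is nonnegative, with integral $\alpha:=\operatorname{arccot}\delta$;*
4. *$c$ is bounded on the collar $0\le v\le\varepsilon$, uniformly in $\varepsilon$.*

*If $a$ ranges over a compact subset of a finite-dimensional affine space of seeds, the estimates are uniform, and $c,B,B_u$ depend continuously on $a$, locally uniformly on $\Sigma_\varepsilon^*$.*

The seed may be arbitrarily large outside $U$. The constants in $O(\cdot)$ may depend on $a$, but $\kappa$ and $K$ do not.

*Proof.* Let $\mathcal H^s$ be the Sobolev space of odd real $2\pi$-periodic functions. We will take $c=a+\phi$ and $B=\delta b$ on $M$, and match this to a solution on the collar.

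**Step 1: the hyperbolic equation on $M$.** Fix a smooth $\chi(u)$ equal to $1$ on $[0,\frac32]$ and $0$ on $[2,\pi]$, extended evenly and periodically. For symmetric $\phi\in H^2(M)$, put $p=\operatorname{Im}(a+\phi)$. On $R_0$ solve $b(0,v)=\beta(v)$ and
$$b_u(u,v)=(1-\chi(u))\operatorname{Im}a(u,0)+\chi(u)\int_{-1}^0pb\,dv'-\int_v^0pb\,dv'.\tag{6}$$

First cut off $p$ near the two cone points, within $U_0$. Then (6) is a linear ODE in $u$ with values in $C[-3,0]$, so it has a unique solution. On $U_0$ it reads $b_u=-\int_v^{-1}pb\,dv'$ with zero initial data. Hence $b=0$ on $U_0$, and the cutoff has no effect.

We have $b_{uv}=pb$ and $b_v=\beta'+\int_0^upb\,du'$. Together with (6), this shows that $b\in C^1$, and that $pb\in H^k$ implies $b\in H^{k+1}$. Since $H^2$ is an algebra, two applications give $b\in H^3(R_0)$. The same estimates applied to differences show that $\phi\mapsto b$ is bounded and Lipschitz from bounded subsets of $H^2$ to $H^3$.

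Both $p$ and $\operatorname{Im}a$ vanish on the left, right and bottom mirror sides. The formulas for $b_u$ and $b_v$ show that the normal derivative of $b$ vanishes there. Also $b=0$ near the folded side. So $b$ extends to a symmetric function in $H^3(M)$.

**Step 2: the elliptic equation on $M$.** Given a symmetric $(0,1)$-form $\vartheta$ of class $H^1$ and $f\in\mathcal H^{3/2}$, there is a unique symmetric $\phi\in H^2(M)$ with
$$\bar\partial\phi=\vartheta,\qquad \operatorname{Im}\phi(\cdot,0)=f,\qquad\int_0^{2\pi}\operatorname{Re}\phi(u,0)\,du=0.$$
Indeed, solve the $\bar\partial$-equation on a slightly larger open surface, symmetrize, and correct the boundary values by the Schwarz integral on $D$. The solution operator is bounded by the open mapping theorem.

For $\|f\|_{3/2}\le1$ and small $\delta$, Step 1 and the contraction principle now give a solution $\phi=\phi_\delta(f)$ of
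$$2\phi_{\bar z}=\delta^2bb_u$$
with these boundary conditions. The map $\phi_0$ is linear and independent of $a$. The difference $\phi_\delta-\phi_0$ has size and Lipschitz constant $O(\delta^2)$. The pair $(a+\phi,\delta b)$ solves (1) on $M$.

For $-1\le v\le0$, expand $r=\sum r_n(v)\cos nu$ and $p=\sum p_n(v)\sin nu$, with $p_0=0$. Define
$$A^0=\delta b_u(\cdot,0),\qquad \Omega_n=r_n(0)+p_n(0).$$
Equation (1) gives $(r_n+p_n)'=-n(r_n+p_n)-\delta^2(bb_u)_n$. Therefore
$$|\Omega_n|\le e^{-n}|(r_n+p_n)(-1)|+\delta^2\|(bb_u)_n\|_{L^2(-1,0)}.$$
Both $bb_u$ and $pb$ lie in $H^2$. Using (6) for $A^0$, we conclude that $A^0$ and $\Omega=\sum\Omega_n\cos nu$ are bounded Lipschitz functions of $f$ with values in $H^2(\mathbb R/2\pi\mathbb Z)$. They thus have half a derivative more than $f$.

**Step 3: the collar.** Fix $\delta$. Choose $\sigma\in C_c^\infty(0,\varepsilon)$ with $\sigma\ge0$ and $\int\sigma=\alpha<\pi/2$. On $0\le v\le\varepsilon$ we seek $r$ even and $p,A$ odd in $u$, and put
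$$B=\sigma(v)+\tilde B,\qquad \tilde B=\int_0^uA\,du'.$$
With $E=-\tilde BA$ and $\tilde E=\tilde Bp$, system (1) becomes
$$r_n'=-np_n,\qquad p_n'=-nr_n-\sigma A_n+E_n,\qquad A_n'=\sigma p_n+\tilde E_n.\tag{7}$$
We impose
$$r_n(0)+p_n(0)=\Omega_n,\qquad A_n(0)=A^0_n,\qquad p_n(\varepsilon)=0.$$

First treat $E,\tilde E$ as given. Write $y_n=(r_n,p_n,A_n)$ and $\mathcal E_n=\int_0^\varepsilon(|E_n|+|\tilde E_n|)\,dv$. We claim that there is a unique solution, and that
$$\sup|y_n|\le K_\delta\big(|\Omega_n|+|A^0_n|+\mathcal E_n\big),\tag{8}$$
with $K_\delta$ independent of $n$ and $\varepsilon$.

For $n=0$ the solution is $r_0=\Omega_0$. For $n\ge1$, solve $\theta'=\sigma-n\sin\theta$ with $\theta(0)=0$. Then $0\le\theta\le\alpha$. In the variables
$$X_1=r_n+p_n\cos\theta+A_n\sin\theta,\qquad X_2=-p_n\sin\theta+A_n\cos\theta,$$
the system is triangular:
$$\begin{aligned}
X_1'&=-n\cos\theta\,X_1+E_n\cos\theta+\tilde E_n\sin\theta,&X_1(0)&=\Omega_n,\\
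X_2'&=n\sin\theta\,X_1-E_n\sin\theta+\tilde E_n\cos\theta,&X_2(0)&=A^0_n,\\
r_n'&=n\cos\theta\,(r_n-X_1+X_2\tan\theta),&r_n(\varepsilon)&=(X_1-X_2\tan\theta)(\varepsilon).
\end{aligned}$$
The first equation bounds both $\sup|X_1|$ and $\cos\alpha\int n|X_1|$ by $|\Omega_n|+\mathcal E_n$. The second then bounds $X_2$. Solving the third backwards gives $|r_n|\le\sup|X_1-X_2\tan\theta|$. This proves (8).

Now use the norm
$$\|y\|^2=\sum_n(1+n)^4\sup_v|y_n(v)|^2$$
on functions with continuous Fourier coefficients. It controls the supremum norm, and multiplication is bounded in it, uniformly in $\varepsilon$. The quadratic terms $E,\tilde E$ enter (8) with a factor $\varepsilon$. So for small $\varepsilon$, the contraction principle solves the nonlinear problem. The solution is bounded and Lipschitz in $f$, uniformly in $\varepsilon$.

From (7),
$$(p_n+iA_n)'=i\sigma(p_n+iA_n)-nr_n+E_n+i\tilde E_n.$$
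Integrate this and use $p_n(\varepsilon)=0$. Using the trivial bound instead when $n\varepsilon>1$, we get
$$|p_n(0)\cos\alpha-A^0_n\sin\alpha|\le2\min(1,n\varepsilon)\sup|y_n|+\mathcal E_n.$$
Since $\min(1,n\varepsilon)\le(n\varepsilon)^{1/2}$ and $\tan\alpha=1/\delta$, the collar solution satisfies
$$p(\cdot,0)=b_u(\cdot,0)+\mathcal R(f).\tag{9}$$
Here $\mathcal R$, as a map into $\mathcal H^{3/2}$, has size and Lipschitz constant $O_\delta(\varepsilon^{1/2})$.

**Step 4: matching.** The quantities $B$, $B_u$ and $r_n+p_n$ already agree at $v=0$. By (6) and (9), the two values of $p$ agree exactly when
$$f=\chi\Big(\int_{-1}^0pb\,dv-\operatorname{Im}a(\cdot,0)\Big)+\mathcal R(f).\tag{10}$$

The first term involves only $U$, and (6) restricts to a closed equation on $U$. In this paragraph $K'$ denotes constants independent of $a$ and $\kappa$. For small $\delta$, the map $f\mapsto p|_U\in H^2(U)$ has size and Lipschitz constant at most $K'$ on the unit ball. The data of (6) on $U$ have $C^2$ norm at most $K'\kappa$. So $f\mapsto b|_U\in H^2(U)$ has size and Lipschitz constant at most $K'\kappa$. The first term of (10) therefore has Lipschitz constant at most $K'\kappa$. Its norm at $f=0$ is at most $K'\nu+O(\delta^2)$.

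Choose $\kappa$ small, then $\delta$, then $\varepsilon$. The right side of (10) is then a $\frac12$-contraction of the unit ball of $\mathcal H^{3/2}$. Its fixed point has norm at most $2K'\nu+O(\delta)$. This gives assertions 1–4. All the contractions are uniform and continuous in $a$, which gives the last assertion of the proposition.

**Step 5: smoothness.** Extend $c,B$ to $\Sigma_\varepsilon$ by symmetry. Since $p=0$ on the top side, $c$ is continuous on $\Sigma_\varepsilon^*$. On $R_\varepsilon$,
$$B(u,v)=B(0,v)+\int_0^uA^0\,du'+\int_0^u\!\!\int_0^vpB\,dv'\,du'.\tag{11}$$
The identity persists across the mirror sides, across which $B$ is even and $pB$ is odd. The function $B(0,\cdot)$ is smooth and vanishes near its endpoints, and $B=0$ near the folded side.

Thus $B\in C^1$, and $2c_{\bar z}=BB_u$ holds weakly on $\Sigma_\varepsilon^*$. Hence $c\in C^{0,1/2}_{\rm loc}$. If $c,B\in C^{k,1/2}_{\rm loc}$, then (6) gives $A^0\in C^{k,1/2}$, and (11) gives $B\in C^{k+1,1/2}$. Elliptic regularity then gives $c\in C^{k+1,1/2}_{\rm loc}$. By induction both functions are smooth.

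Near the zeros of $Q$, we have $B=0$ and $\phi$ is holomorphic. So the pair is admissible. ∎

## 5. Controlling the holonomy

### Hill's equation

Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$. Fix a smooth $\mathbb K$-valued function $c_0$ on a compact interval $I$. For $c\in c_0+C_c^\infty(\operatorname{int}I,\mathbb K)$, solve $\psi''+\frac12(c+t)\psi=0$ with $(\psi,\psi')$ initially the identity matrix. Let $\Psi(c)\in SL_2(\mathbb K[t]/(t^2))$ be the terminal value of $(\psi,\psi')$. Put
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\mathcal S_{\mathbb K}=\Big\{(1-tPJ)X:\ X\in SL_2(\mathbb K),\ P=\sum_j y_jy_j^{\mathsf T},\ y_j\in\mathbb K^2\Big\},$$
where the sums are finite. Note that $\mathcal S_{\mathbb C}$ is the whole group.

**Lemma 4.** *There is a group element $\Psi_1$ such that every element of $\Psi_1\mathcal S_{\mathbb K}$ equals $\Psi(c)$ for some $c$ at which $d\Psi$ is surjective.*

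*Proof.* Variation of constants gives
$$\dot\Psi\Psi^{-1}=-\tfrac12\Big(\int_I\dot c\,\psi\psi^{\mathsf T}\Big)J,\qquad
\Psi=\Big(1-\tfrac t2\Big(\int_I\psi\psi^{\mathsf T}\Big)J\Big)\Psi|_{t=0}.\tag{12}$$

*The differential is surjective when $c$ is nonconstant.* Otherwise there is a nonzero $\mathbb K[t]/(t^2)$-linear functional $\mu$ on symmetric matrices such that $h=\mu(\psi\psi^{\mathsf T})$ has zero $t$-coefficient. Products of solutions satisfy
$$h'''+2(c+t)h'+c'h=0.$$
The $t$-coefficient of this equation gives $h'=0$. Then $c'h=0$, so $h=0$. But $\psi\psi^{\mathsf T}$ and its first two derivatives form a basis of the symmetric matrices. Hence $\mu=0$, a contradiction.

*The closure of the image contains $\mathcal S_{\mathbb K}$.* A continuous piecewise smooth curve with $\det(\psi,\psi')=1$ solves Hill's equation at $t=0$, with a piecewise smooth potential plus point masses. Indeed, each jump of $\psi'$ is a multiple of $\psi$. Point masses at the endpoints adjust the initial and final derivatives. Replacing point masses by narrow bumps approximates the resulting $\Psi$ by values at allowed potentials.

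By (12), it therefore suffices to find such a curve on $I$, running from $(1,0)^{\mathsf T}$ to the first column of $X$, with $\frac12\int\psi\psi^{\mathsf T}$ close to $P$. We may assume all $y_j\ne0$.

Independent vectors $y,y'$ can be joined in time $2\tau$ by the broken line through $\tau(y+y')/\det(y,y')$, spending time $\tau$ on each leg. This line satisfies $\det(\psi,\psi')=1$. Use such lines to visit all the points $(3/\tau)^{1/2}y_j$, passing through a fixed generic vector between successive stops. Then go to the circle
$$s\mapsto\varrho\big(\cos(s/\varrho^2),\sin(s/\varrho^2)\big)^{\mathsf T},$$
spend all spare time on it, and finish at the required endpoint in the same way.

As $\tau\to0$, each of the two legs adjacent to $(3/\tau)^{1/2}y_j$ contributes $y_jy_j^{\mathsf T}+o(1)$ to $\int\psi\psi^{\mathsf T}$. The other legs contribute $o(1)$, and the circle contributes $O(\varrho^2)$. Taking $\varrho$ small and then $\tau$ small proves the claim.

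Finally, split $I$ into two halves, so that $\Psi$ is the product of the two terminal values. Fix a nonconstant potential on the first half, with terminal value $\Psi_1$. Its perturbations give a whole neighbourhood of $\Psi_1$, with surjective differential. Approximate the given element of $\mathcal S_{\mathbb K}$ on the second half, and correct the error on the first. ∎

### A model solution of the closing conditions

Fix a nonzero $\beta\ge0$ as in Proposition 3. Choose $k>0$ so large that
$$\int\beta e^{-kv}dv>1>\int\beta e^{kv}dv.$$
Let $\mathcal K\subset D'$ be the union of four sets:

- the folded bottom circle, which is a tripod;
- the disc $\Delta$;
- the segment $\{0\}\times[-3,0]$;
- the rectangle $[-3,3]\times[-\frac32,\frac12]$, which is a neighbourhood of $U$.

Its complement is connected, through the gap $3<u<2\pi-3$.

A *model* is a continuous symmetric function $a^*$ on $\mathcal K\setminus\{o\}$ that equals $-\frac7{18}w^{-3}$ on $\Delta$, equals $k^2/2$ on the rectangle, and is smooth on each remaining arc. Outside $\Delta$, it can be varied by real functions on $\gamma_3$ and by complex functions on $\gamma_2$. The conjugate change is then made on the mirror image of $\gamma_2$.

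Solve (2) along $\mathcal K$ with $(c,B)=(a^*,0)$. This gives $m\in W$ and $\Pi\in\mathrm{St}$ as before. Define
$$C=Y_v(0,0)-\int_{-1}^0\beta(v)Y_v(0,v)\,dv\in W.\tag{13}$$
On this segment, modulo $t$, we have $Y_{vvv}=k^2Y_v$. Hence $\langle Y_v(0,v),Y_v(0,v')\rangle=\cosh k(v-v')$, and
$$\langle C,C\rangle|_{t=0}=\Big(1-\int\beta e^{kv}dv\Big)\Big(1-\int\beta e^{-kv}dv\Big)<0.$$
So $C$ is timelike. This is the purpose of $\beta$.

**Lemma 5.** *There is an affine family of models $a^*_\xi$, $\xi\in\mathbb R^{12}$, such that*
$$\mathcal P(m,C,\Pi):=\big(\langle m,C\rangle,\ \Pi-(L,q(m,C))\big)\in\mathbb D\times\mathbb R^{10}$$
*vanishes at $\xi=0$ and has invertible derivative there. The difference is taken in a chart of $\mathrm{St}$.*

*Proof.* Fix the model on $\gamma_1$. This fixes $C$.

Apply the real case of Lemma 4 on the part of $\gamma_3$ outside $\Delta$. By (3), $W$ is identified with the real symmetric matrices over $\mathbb D$. Absorb $\Psi_1$ into this identification. Since $\mathcal S_{\mathbb R}$ is invariant under left multiplication by $SL_2(\mathbb R)$, we may also assume that the definite matrix $C|_{t=0}$ is a multiple of the identity. We can then realize
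$$m=\Psi\begin{pmatrix}0&1\\1&0\end{pmatrix}\Psi^{\mathsf T},\qquad\Psi=1-tPJ,$$
for every positive semidefinite $P$.

For this $m$, the constant term of $\langle m,C\rangle$ is zero. Its $t$-coefficient is a constant plus a nonzero multiple of $P_{11}-P_{22}$. Choose $P$ to make it zero. By Lemma 4, variations of the potential realize every infinitesimal variation of the unit vector $m$, including the multiples $\mathbb D C$. So two real parameters control $\langle m,C\rangle$ with invertible derivative.

Next apply the complex case of Lemma 4 on the part of $\gamma_2$ outside $\Delta$. The group $SL_2(\mathbb C[t]/(t^2))$ acts transitively on $\mathrm{St}$. We can therefore arrange $\Pi=(L,q(m,C))$, with ten real parameters controlling $\Pi$ with invertible derivative. These parameters affect neither $m$ nor $C$. The full derivative is block triangular and invertible. ∎

## 6. Proof of the theorem

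**Existence.** Choose a small closed ball $\mathcal B$ about $0\in\mathbb R^{12}$ on which the map of Lemma 5 is a diffeomorphism onto its image. By Brouwer degree, every continuous map uniformly close enough to it has a zero.

Subtract a fixed seed from $a_0^*$. The result, and the twelve direction functions of the family, are continuous on $\mathcal K$ and holomorphic in its interior. Apply Mergelyan's theorem to these thirteen functions in the disc $D'$, and symmetrize. We obtain an affine family of seeds $a_\xi$ with $a_\xi-a_\xi^*$ arbitrarily small on $\mathcal K$, uniformly for $\xi\in\mathcal B$. The models are real constants near $U$, so Cauchy's estimates make $\|\operatorname{Im}a_\xi\|_{C^2(U)}$ arbitrarily small as well.

Apply Proposition 3 to these seeds. Along the left side, (2) gives
$$N(0,0)=S-\delta\int_{-1}^0\beta Y_v\,dv.$$
Across the collar, $Y_{vv}=\sigma N+O_\delta(1)$ and $N_v=-\sigma Y_v$. Hence
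$$\begin{aligned}
T&=\cos\alpha\,Y_v(0,0)+\sin\alpha\,N(0,0)+O_\delta(\varepsilon)\\
&=\sin\alpha\Big[S+\delta\Big(Y_v(0,0)-\int_{-1}^0\beta Y_v\,dv\Big)\Big]+O_\delta(\varepsilon).
\end{aligned}$$

Choose the approximation error small, then $\delta$, then $\varepsilon$. By assertion 1 of Proposition 3, the coefficients of (2) along our paths in $M$ are uniformly close to those of the model. Comparing with (13), the triple $(m^\circ,T^\circ/\delta,\Pi)$ is as close as we wish to the model triple $(m,C,\Pi)$, uniformly on $\mathcal B$. It is also continuous in $\xi$.

Thus $\mathcal P(m^\circ,T^\circ/\delta,\Pi)=0$ for some $\xi$. This is (5). Lemma 2 and Proposition 1 give a Bonnet pair on $\Sigma=\Sigma_\varepsilon$ for every unit timelike $e$. This proves assertion 1.

**Removing symmetries and coverings.** From now on set $t=0$. Since $B\not\equiv0$, system (2) shows that the values of $Y$ span $\mathbb R^{4,1}$.

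Let $\mathcal C$ be the group of conformal or anticonformal automorphisms of the universal cover that commensurate $\pi_1\Sigma$. It is countable, because an element is determined by the homomorphism it induces from a finite-index subgroup of $\pi_1\Sigma$ into $\pi_1\Sigma$.

For $\varphi\in\mathcal C$, let $|d\varphi|$ be its stretch factor in the flat metric $|Q|$. Then $\varphi$ preserves $h_e$ exactly when
$$\big\langle\,|d\varphi|\,Y\circ\varphi-Y,\ e\big\rangle\equiv0.\tag{14}$$
This is a linear condition on $e$. We claim that it is nontrivial unless $\varphi\in\pi_1\Sigma$.

Suppose $|d\varphi|\,Y\circ\varphi=Y$. Since $Y$ is null and $\langle dY,dY\rangle=|Q|$, comparing induced metrics gives $|d\varphi|^4=1$. So $\varphi$ is a flat isometry and $Y\circ\varphi=Y$.

A straight segment between cone points that leaves the bottoms of the tiles has length greater than $6$. The segments along the bottoms have length $1$ or $2\pi-2<6$. Hence $\varphi$ permutes those of length $2\pi-2$. The group $\Gamma$ is transitive on these segments and realizes all four local symmetries of each. So $\varphi$ agrees locally, and therefore globally, with an element of $\Gamma$. By the faithfulness in Lemma 2, $Y\circ\varphi=Y$ now gives $\varphi\in\pi_1\Sigma$. This proves the claim.

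Choose $e$ outside the countably many proper subspaces (14). Lifts of isometries of $(\Sigma,h_e)$ lie in $\mathcal C$. So does the fundamental group of any surface that $(\Sigma,h_e)$ covers isometrically. Assertion 3 follows.

If $F^-=\Phi\circ F^+\circ\varphi$, then $\varphi$ is an isometry of $h_e$, hence the identity. This contradicts Proposition 1, and assertion 2 follows.

Finally, $h_e$ determines $\pm e$, even when $h_e$ is known only up to scale, because the values of $Y$ span. The surface $\Sigma$ has finitely many conformal or anticonformal automorphisms. So each $h_e$ is homothetic to only finitely many others, and we obtain uncountably many pairs. ∎

## 7. Self-intersections are necessary

The following complement is independent of the construction. It is a direct consequence of the positive mass theorem with corners, introduced by Miao [M], and may be known to specialists.

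We use this case of [LL, Theorem 1.1]. Suppose a connected orientable 3-manifold with a Lipschitz metric is, outside a compact set, isometric to the exterior of a Euclidean ball. If its distributional scalar curvature is nonnegative, then it is isometric to $\mathbb R^3$.

**Proposition 6.** *Two embeddings $F^\pm$ of a closed connected surface in $\mathbb R^3$ with the same metric and mean curvature are congruent.*

*Proof.* Reversing both normals if necessary, assume $n^-$ points into the unbounded complementary region $\mathcal U^-$ of $F^-(\Sigma)$. Place $F^+(\Sigma)$ in a large flat 3-torus, and let $\mathcal U^+$ be the complementary region out of which $n^+$ points. Glue the closures of $\mathcal U^\pm$ by $F^-\circ(F^+)^{-1}$.

In Fermi coordinates the resulting metric is Lipschitz, and it is flat off $\Sigma$. The singular part of its scalar curvature is a multiple of the jump in mean curvature, which is zero. So the glued manifold is isometric to $\mathbb R^3$. On each piece the isometry is locally a Euclidean motion. Hence the two second fundamental forms agree, and the embeddings are congruent. ∎

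## References

[AF] A. Alarcón, F. Forstnerič, *Null curves and directed immersions of open Riemann surfaces*, Invent. Math. 196 (2014).

[BHS] A. I. Bobenko, T. Hoffmann, A. O. Sageman-Furnas, *Compact Bonnet pairs: isometric tori with the same curvatures*, Publ. Math. IHÉS 142 (2025), 241–293.

[BDPP] F. Burstall, N. Donaldson, F. Pedit, U. Pinkall, *Isothermic submanifolds of symmetric R-spaces*, J. Reine Angew. Math. 660 (2011).

[BHPS] F. Burstall, T. Hoffmann, F. Pedit, A. O. Sageman-Furnas, *Bonnet pairs, isothermic surfaces and the retraction form*, arXiv:2506.13312.

[BPP] F. Burstall, F. Pedit, U. Pinkall, *Schwarzian derivatives and flows of surfaces*, Contemp. Math. 308 (2002).

[JMN] G. Jensen, E. Musso, L. Nicolodi, *Compact surfaces with no Bonnet mate*, J. Geom. Anal. 28 (2018).

[KPP] G. Kamberov, F. Pedit, U. Pinkall, *Bonnet pairs and isothermic surfaces*, Duke Math. J. 92 (1998).

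[LT] H. B. Lawson, R. Tribuzy, *On the mean curvature function for compact surfaces*, J. Differential Geom. 16 (1981).

[LL] D. A. Lee, P. G. LeFloch, *The positive mass theorem for manifolds with distributional curvature*, Comm. Math. Phys. 339 (2015).

[M] P. Miao, *Positive mass theorem on manifolds admitting corners along a hypersurface*, Adv. Theor. Math. Phys. 6 (2002).

[P] M. Pember, *Lie applicable surfaces*, arXiv preprint, June 2016.

[S] I. Kh. Sabitov, *Isometric surfaces with a common mean curvature and the problem of Bonnet pairs*, Sb. Math. 203 (2012), 111–152.

[SV] A. M. Sonnet, E. G. Virga, *Soft elasticity of soft shells*, arXiv:2610.27263.
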